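\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}

\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}

\title[Normal Curvature of Complex Projective Spaces]{Ahlfors' Schwarzian and the Normal Curvature of Complex Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C42; Secondary 53C27, 53C24, 30C99}

\keywords{Normal curvature, Schwarzian derivative, Veronese embedding, Dirac operator, calibration}


\begin{document}

\begin{abstract}
For every $n\ge2$ and in every codimension, the Veronese embedding is shown to be the unique immersion of $\CP^n$ into the unit ball with least normal curvature. This settles the complex case of a question of Petrunin. The result follows from a sharp bound for Ahlfors' Schwarzian along geodesics, valid for conformal immersions of any closed symplectic manifold. The proof combines a convexity property of the conformal factor with a new vanishing theorem for the spin$^c$ index.
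\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold, and let $F:M\to\R^N$ be a smooth immersion with second fundamental form $h$. The \emph{normal curvature} of $F$ is
$$
\kappa(F)=\max_{|X|=1}|h(X,X)|\,,
$$
the largest curvature in $\R^N$ of a geodesic of the induced metric. Gromov \cite{gromov} asked how small $\kappa(F)$ can be when $M$ is prescribed, $N$ is large, and $F(M)$ lies in the closed unit ball $\mathbb{B}^N$. For spheres the minimum is $1$. For the $m$-torus it is $\sqrt{3m/(m+2)}$, by a construction of Gromov and a lower bound of Petrunin \cite{petrunin:tori}. For $S^m\times S^1$ it is $\sqrt{3/2}$, as Chodosh and Li \cite{chodosh-li} showed.

For complex projective space the natural candidate is the \emph{Veronese embedding}
\begin{equation}
\Phi([z])=\sqrt{\frac{n+1}{n}}\left(zz^*-\frac{I}{n+1}\right),\qquad z\in\mathbb{C}^{n+1},\ |z|=1\,,
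\label{eq:veronese}
\end{equation}
which maps $\CP^n$ into the unit sphere of the traceless Hermitian matrices and has $\kappa(\Phi)^2=2n/(n+1)$. We give the same name to any map obtained from $\Phi$ by a diffeomorphism of the domain and a linear isometric embedding of the target.

Petrunin \cite{petrunin:veronese} proved that a closed submanifold of $\mathbb{B}^N$ with $\kappa<2/\sqrt3$ is homeomorphic to a sphere, so that $\Phi$ is optimal when $n=2$. He asked whether the Veronese embeddings of the real, complex and quaternionic projective spaces are optimal in all dimensions. Chow and Wan \cite{chow-wan:three} answered the question for $\mathbb{RP}^3$. In \cite{chow-wan:veronese} they obtained the sharp bound for $\CP^n$, with its case of equality, provided that the induced metric is almost Hermitian with harmonic fundamental form; they also proved a quaternionic analogue. An arbitrary immersion need not induce such a metric, and we know of no case $n\ge3$ that has been treated in the literature without this restriction.

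Our aim is to answer the question for all complex projective spaces. The real and quaternionic cases are not addressed here. Throughout the paper $M$ has dimension $m=2n\ge4$. Call $M$ \emph{admissible} if it has a spin$^c$ structure whose Dirac operator has nonzero index. This is a condition on the smooth manifold alone. As we recall in Section 4, it holds for every closed symplectic manifold and for every manifold homotopy equivalent to $\CP^n$.

\begin{thm}\label{thm:ball}
Let $M^{2n}$ be admissible; for instance, let $M=\CP^n$. Then every immersion $F:M\to\mathbb{B}^N$ satisfies
$$
\kappa(F)\ge\sqrt{\frac{2n}{n+1}}\,.
$$
Equality holds if and only if $M$ is diffeomorphic to $\CP^n$ and $F$ is a Veronese embedding.
\end{thm}

We obtain Theorem 1 from a result on conformal immersions. For a regular curve $\varphi$ in Euclidean space, Ahlfors \cite{ahlfors} defined the Schwarzian
$$
S_1\varphi=\frac{\langle\varphi''',\varphi'\rangle}{|\varphi'|^2}-3\frac{\langle\varphi'',\varphi'\rangle^2}{|\varphi'|^4}+\frac32\frac{|\varphi''|^2}{|\varphi'|^2}\,.
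$$
Let $\mathbf g$ be a metric on $M$, and let $f$ be a conformal immersion of $(M,\mathbf g)$ into the unit sphere $S^N\subset\R^{N+1}$, with induced metric $\widehat{\mathbf g}=e^{2\sigma}\mathbf g$. For a $\mathbf g$-unit vector $X$ put $S_1f(X)=S_1(f\circ\gamma)(0)$, where $\gamma$ is the $\mathbf g$-geodesic with $\gamma'(0)=X$. A constant upper bound for $S_1f$ is the analogue, along each geodesic, of Nehari's univalence condition $|\mathcal Sf|\le\pi^2/2$; see \cite{nehari}, \cite{chuaqui-gevirtz}.

\begin{thm}\label{thm:schwarzian}
Let $M^{2n}$ be admissible, and let $f:(M,\mathbf g)\to S^N$ be a conformal immersion with $\sigma\ge0$. Suppose that
\begin{equation}
S_1f(X)\le\frac{n}{n+1}\qquad\text{for all unit vectors }X\,.
\label{eq:criterion}
\end{equation}
Then $\sigma\equiv0$, equality holds throughout \eqref{eq:criterion}, and $f$ is a Veronese embedding of $\CP^n$.
\end{thm}

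Two lemmas in the proof of Theorem 2 adapt the work of Chuaqui, Duren and Osgood \cite{cdo} on lifts of harmonic mappings. They restrict a conformal immersion to geodesics and split Ahlfors' Schwarzian into a contribution of the conformal factor and a contribution of the normal curvature. An upper bound then becomes a convexity property of $e^{-\sigma/2}$, and an extremal mapping is recognized by the circle it must contain. Lemmas 1 and 2 are versions of the splitting and the convexity, and circles also appear in our case of equality. With the Gauss equation, these lemmas show that \eqref{eq:criterion} makes a certain Schr\"odinger operator on $M$ nonnegative, and our third theorem says that this operator cannot be positive.

To state it, identify $2$-forms with skew matrices by means of an orthonormal frame, and let $\mathcal B$ be the set of $2$-forms $\alpha$ at a point with $|\alpha(X,Y)|\le|X||Y|$. Write $R_{abcd}$ for the curvature tensor, with $R_{abab}$ the sectional curvatures, and $\Sc$ for the scalar curvature. Define a continuous function on $M$ by
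\begin{equation}
\beta=\max_{\alpha,\eta\in\mathcal B}\ \frac12\sum_{a,b,c,d}R_{abcd}\,\alpha_{ab}\,\eta_{cd}\,.
\label{eq:beta}
\end{equation}

\begin{thm}\label{thm:index}
For every Riemannian metric on an admissible manifold, the lowest eigenvalue of the operator $L=-4\Delta+\Sc-\beta$ is at most zero.
\end{thm}

For oriented four-manifolds with $b_2>0$ the conclusion follows from the Weitzenb\"ock formula for self-dual forms; compare Gursky \cite{gursky}. In general we use harmonic spinors. Sharp spin$^c$ estimates for the scalar curvature of $\CP^n$ were found by Goette and Semmelmann \cite{goette-semmelmann} and by Cecchini, Hirsch and Zeidler \cite{chz}, who control the curvature of the line bundle by a comparison map and by the stable $2$-systole, respectively. Neither is available to us, and the point of Theorem 3 is that the line bundle does not appear in its conclusion.

Theorems 1 and 2 are deduced from Theorem 3 in Section 3. The proof of Theorem 3 occupies Sections 4 and 5, which are independent of Sections 2 and 3. The last section contains examples and two corollaries.

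\section{Ahlfors' Schwarzian and convexity along geodesics}

We need two properties of $S_1$. The first is due to Ahlfors \cite{ahlfors} and the second to Chuaqui and Gevirtz \cite{chuaqui-gevirtz}.

\begin{thma}
If $T$ is a M\"obius transformation of Euclidean space, then $S_1(T\circ\varphi)=S_1\varphi$. If $\varphi$ has speed $v$ and curvature $\kappa$, then
\begin{equation}
S_1\varphi=(v'/v)'-\tfrac12(v'/v)^2+\tfrac12v^2\kappa^2\,.
\label{eq:S1}
\end{equation}
\end{thma}

Let $f:(M,\mathbf g)\to S^N$ be a conformal immersion. In this section and the next, $h$ is the second fundamental form of $f$ as a map into $\R^{N+1}$ and $H$ is its trace. The trace and the norms of these two tensors are taken in $\widehat{\mathbf g}$, while derivatives of $\sigma$ are taken in $\mathbf g$. Since $\langle h,f\rangle=-\widehat{\mathbf g}$, we have
\begin{equation}
|H|\ge m\,,\quad\text{with equality only where }H=-mf\,.
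\label{eq:H}
\end{equation}
Put
$$
k=\frac{2n}{n+1}=\frac{2m}{m+2}\,,
$$
so that \eqref{eq:criterion} reads $2S_1f\le k$.

The first formula below extends Lemma 1 of \cite{cdo}; see Stowe \cite{stowe} for a tensorial treatment of Ahlfors' derivative. The averaging that follows it is modeled on Petrunin's form of the Gauss equation \cite{petrunin:tori}.

\begin{lem}\label{lem:split}
Let $X$ be a $\mathbf g$-unit vector, and let $\kappa_e=|h(e^{-\sigma}X,e^{-\sigma}X)|$ be the normal curvature in its direction. Then
\begin{equation}
S_1f(X)=\Hess\sigma(X,X)-(X\sigma)^2+\tfrac12|\nabla\sigma|^2+\tfrac12e^{2\sigma}\kappa_e^2\,.
\label{eq:split}
\end{equation}
If \eqref{eq:criterion} holds, then
\begin{equation}
(m+2)\bigl(2\Delta\sigma+(m-2)|\nabla\sigma|^2\bigr)+e^{2\sigma}\bigl(|H|^2+2|h|^2\bigr)\le2m^2\,,
\label{eq:average}
\end{equation}
with equality at a point only if $2S_1f(X)=k$ for all unit $X$ there.
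\end{lem}

\begin{proof}
The curve $f\circ\gamma$ has speed $e^\sigma$. Its curvature satisfies $\kappa^2=\kappa_i^2+\kappa_e^2$, where $\kappa_i$ is the geodesic curvature of $\gamma$ in $\widehat{\mathbf g}$. As $\gamma$ is a $\mathbf g$-geodesic, $e^{2\sigma}\kappa_i^2=|\nabla\sigma|^2-(X\sigma)^2$. Substitution in \eqref{eq:S1} gives \eqref{eq:split}.

For a symmetric $m\times m$ matrix $A$, the mean of $\langle AX,X\rangle^2$ over the unit sphere is $\bigl((\operatorname{tr}A)^2+2|A|^2\bigr)/\bigl(m(m+2)\bigr)$. Hence the mean of $2S_1f(X)$ is
$$
\frac2m\Delta\sigma+\frac{m-2}{m}|\nabla\sigma|^2+e^{2\sigma}\frac{|H|^2+2|h|^2}{m(m+2)}\,.
$$
This is at most $k$, and $m(m+2)k=2m^2$.
\end{proof}

The averaged inequality does not suffice, because of its gradient term. To control that term we return to the individual geodesics. The inequality \eqref{eq:convexity} is the counterpart of the convexity in Theorem 4 and Lemma 5 of \cite{cdo}, and \eqref{eq:gradient} takes the place of the angle estimates in \cite{petrunin:tori} and \cite{chodosh-li}.

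\begin{lem}\label{lem:convexity}
If \eqref{eq:criterion} holds, then $y=e^{-\sigma/2}$ satisfies
\begin{equation}
\Hess y+\tfrac14ky\,\mathbf g\ge\tfrac14y^{-3}\mathbf g\,.
\label{eq:convexity}
\end{equation}
If also $\sigma\ge0$, then
\begin{equation}
(m+2)|\nabla\sigma|^2\le(m-2)(e^\sigma-1)\,.
\label{eq:gradient}
\end{equation}
\end{lem}

\begin{proof}
A curve in the unit sphere has curvature at least $1$. So along a unit-speed $\mathbf g$-geodesic, \eqref{eq:S1} gives $\sigma''-\frac12\sigma'^2\le\frac12(k-e^{2\sigma})$, and
$$
y''=-\tfrac12\bigl(\sigma''-\tfrac12\sigma'^2\bigr)y\ge\tfrac14(y^{-3}-ky)\,.
$$
This is \eqref{eq:convexity}. With $E(y)=\frac14(ky^2+y^{-2})$, it shows that $y'^2+E(y)$ is nondecreasing as long as $y'\ge0$.

Now suppose that $y\le1$. The inequality \eqref{eq:gradient} is trivial at a critical point. At any other point $p$, start a geodesic in the direction of $\nabla y$, and let $[0,t_1)$ be the maximal interval on which $y'>0$. There $y$ increases from $y_0=y(p)$ to a limit $y_1\le1$. Moreover $\liminf_{t\to t_1}y'(t)=0$, by maximality if $t_1<\infty$ and by the boundedness of $y$ if $t_1=\infty$. Since $E$ is convex,
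$$
|\nabla y(p)|^2+E(y_0)\le E(y_1)\le\max\{E(y_0),E(1)\}\,.
$$
The maximum must be $E(1)$, because $\nabla y(p)\ne0$. Multiplying by $4y_0^{-2}$, we find that at $p$
$$
|\nabla\sigma|^2\le(e^\sigma-1)(k-e^\sigma)\le(k-1)(e^\sigma-1)\,.
$$
Finally, $k-1=(m-2)/(m+2)$.
\end{proof}

\section{Extremal immersions: Proofs of Theorems 1 and 2}

We first compare the function $\beta$ of the metric $\widehat{\mathbf g}$ with the second fundamental form.

\begin{lem}\label{lem:gauss}
At every point $\beta\le|h|^2$. If equality holds at $p$, there is an orthogonal complex structure $J$ on $T_pM$ that commutes with all shape operators at $p$.
\end{lem}

\begin{proof}
Let $A_\nu$ be the shape operators for an orthonormal basis of the normal space, chosen so that $A_1=I$ corresponds to the normal $-f$. By the Gauss equation $R_{abcd}=\langle h_{ac},h_{bd}\rangle-\langle h_{ad},h_{bc}\rangle$,
$$
\frac12\sum R_{abcd}\,\alpha_{ab}\,\eta_{cd}=\sum_\nu\operatorname{tr}\bigl(A_\nu\,\alpha A_\nu\eta^T\bigr)\le\sum_\nu|A_\nu|\,|\alpha A_\nu\eta^T|\le|h|^2\,,
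$$
since $\alpha,\eta\in\mathcal B$ have operator norm at most $1$. Equality forces $\alpha A_\nu\eta^T=A_\nu$ for all $\nu$. In particular $\alpha\eta^T=I$, so the two contractions are orthogonal and equal. Thus $J=\alpha$ is skew and orthogonal, and it commutes with each $A_\nu$.
\end{proof}

The next lemma produces the circles. Its hypothesis is pointwise: unlike the complex structure in \cite{chow-wan:veronese}, ours is not known in advance to be parallel, or even continuous.

\begin{lem}\label{lem:circles}
Suppose that $\sigma\equiv0$, that $|h(X,X)|^2=k|X|^4$ for all tangent vectors $X$, and that $\beta\equiv|h|^2$. Then $f$ maps every geodesic to a circle.
\end{lem}

\begin{proof}
Let $h'=\nabla h$, a symmetric trilinear form by the Codazzi equation. For $X\in T_pM$ put $N_X=\{h(X,Y):Y\in T_pM\}$. Covariant differentiation of $|h(X,X)|^2=k|X|^4$ gives
$$
\langle h'(Y,X,X),h(X,X)\rangle=0\qquad\text{for all }X,Y\,.
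$$
Set $Y=X$, and differentiate the resulting polynomial identity on $T_pM$ in a direction $Y$:
$$
3\langle h'(Y,X,X),h(X,X)\rangle+2\langle h'(X,X,X),h(X,Y)\rangle=0\,.
$$
Thus $h'(X,X,X)$ is orthogonal to $N_X$.

The skew endomorphisms that commute with all shape operators form the kernel of a smooth bundle map. On a dense open set this kernel has locally constant dimension, and so is a smooth bundle. Let $p$ lie in that set, and extend the complex structure of Lemma \ref{lem:gauss} to a local section $T$ of the kernel. Near $p$, the endomorphism $J=T(-T^2)^{-1/2}$ is a smooth complex structure with
$$
h(JX,Y)+h(X,JY)=0\,.
$$
It follows that $N_{JX}=N_X$ and that
$$
h'(Z,JX,Y)+h'(Z,X,JY)=-h((\nabla_ZJ)X,Y)-h(X,(\nabla_ZJ)Y)\,.
$$
The choice $(Z,Y)=(JX,X)$ shows that $h'(X,JX,JX)\in N_X$. The choice $(Z,Y)=(X,JX)$ shows that $h'(X,JX,JX)-h'(X,X,X)\in N_X$. Hence $h'(X,X,X)$ belongs to $N_X$, and so it vanishes. By continuity $h'=0$ on $M$.

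Let $\varphi=f\circ\gamma$ for a unit-speed geodesic $\gamma$, and put $X=\gamma'$. Then $\varphi''=h(X,X)$, and $\varphi'''$ is tangential because $h'=0$. By polarization, $\langle\varphi''',Y\rangle=-\langle h(X,X),h(X,Y)\rangle=-k\langle X,Y\rangle$ for tangent $Y$. So $\varphi'''=-k\varphi'$, and $\varphi$ is a circle.
\end{proof}

Immersions with this property were classified by Little \cite{little} and Sakamoto \cite[\S2 and Theorem 3]{sakamoto}. Their theorem is used for the same purpose in \cite{petrunin:veronese} and \cite{chow-wan:three}.

\begin{thmb}
Suppose that an isometric immersion of a closed connected manifold of dimension at least $2$ into Euclidean space maps every geodesic to a circle. Then, up to a similarity, it is a covering of a round sphere or of the Veronese model of $\mathbb{RP}^r$, $\CP^r$, $\mathbb{HP}^r$ $(r\ge2)$ or the Cayley plane $(r=2)$. Each Veronese model is minimal in the unit sphere and has all its Euclidean normal curvatures equal to $\sqrt{2r/(r+1)}$.
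\end{thmb}

\begin{proof}[Proof of Theorem 2]
Let $L=-4\widehat\Delta+\Sc-\beta$ be the operator of Theorem 3 for the metric $\widehat{\mathbf g}$. The Gauss equation gives $\Sc=|H|^2-|h|^2$. By Lemma \ref{lem:gauss} and \eqref{eq:H},
$$
\Sc-\beta\ge|H|^2-2|h|^2\ge2m^2-\bigl(|H|^2+2|h|^2\bigr)\,,
$$
and so \eqref{eq:average} yields
$$
e^{2\sigma}(\Sc-\beta)\ge2m^2(e^{2\sigma}-1)+(m+2)\bigl(2\Delta\sigma+(m-2)|\nabla\sigma|^2\bigr)\,.
$$
We remove the Laplacian by testing $L$ on $W=e^{(m+2)\sigma/2}$. From $e^{2\sigma}\widehat\Delta W=\Delta W+(m-2)\langle\nabla\sigma,\nabla W\rangle$ we get
$$
4e^{2\sigma}\frac{\widehat\Delta W}{W}=(m+2)\bigl(2\Delta\sigma+(3m-2)|\nabla\sigma|^2\bigr)\,.
$$
Subtracting, and using \eqref{eq:gradient} and $e^{2\sigma}-1\ge2(e^\sigma-1)$, we obtain
\begin{equation}
\begin{aligned}
e^{2\sigma}\frac{LW}{W}&\ge2m^2(e^{2\sigma}-1)-2m(m+2)|\nabla\sigma|^2\\
&\ge2m(m+2)(e^\sigma-1)\ge0\,.
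\end{aligned}
\label{eq:supersolution}
\end{equation}

Let $\lambda$ be the lowest eigenvalue of $L$, with eigenfunction $u>0$. By Theorem 3, $\int u\,LW=\lambda\int uW\le0$, the integrals being taken in $\widehat{\mathbf g}$. Hence $LW\equiv0$, and equality holds everywhere in \eqref{eq:supersolution} and in the inequalities leading to it. Therefore
$$
\sigma\equiv0\,,\qquad H=-mf\,,\qquad\beta\equiv|h|^2\,,\qquad2S_1f\equiv k\,.
$$
By \eqref{eq:split}, all normal curvatures equal $\sqrt k$. Lemma \ref{lem:circles} and Theorem B now apply.

The quantity $m^2\kappa_e^2/|H|^2$ is invariant under similarities. It equals $1$ for a round sphere, $2r/(r+1)$ for a Veronese model, and $2n/(n+1)$ for $f$. So $r=n$, and since $\dim M=2n$ the model is $\CP^n$. This space is simply connected, so the covering is a diffeomorphism. Finally, $H=-mf$ shows that the sphere in which $f(M)$ is minimal has center $0$ and radius $1$. Thus $f$ is a Veronese embedding.
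\end{proof}

\begin{proof}[Proof of Theorem 1]
Suppose that $\kappa(F)^2\le k$, and let $\mathbf g$ be the metric induced by $F$. The inverse stereographic projection
\begin{equation}
\Pi(x)=\frac{(2x,\,|x|^2-1)}{1+|x|^2}\,,\qquad x\in\R^N,
\label{eq:stereo}
\end{equation}
is the restriction of a M\"obius transformation of $\R^{N+1}$. The immersion $f=\Pi\circ F$ is conformal, with $e^\sigma=2/(1+|F|^2)\ge1$. For a unit-speed geodesic $\gamma$, Theorem A gives
$$
S_1(f\circ\gamma)=S_1(F\circ\gamma)\le\tfrac12\kappa(F)^2\le\frac{n}{n+1}\,.
$$
By Theorem 2, $\sigma\equiv0$ and $f$ is a Veronese embedding. But then $|F|\equiv1$ and $f=(F,0)$, so $F$ is a Veronese embedding. Conversely, a Veronese embedding has $\kappa^2=k$; see Example 1.
\end{proof}

\section{Spinors and two-forms}

In this section and the next, $M$ carries an arbitrary metric. We write $\langle\alpha,\omega\rangle=\frac12\sum\alpha_{ab}\omega_{ab}$ for $2$-forms. In a suitable orthonormal frame $\omega=\sum_{j=1}^n\lambda_j\,e^{2j-1}\wedge e^{2j}$, and the \emph{mass} of $\omega$ is
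$$
\|\omega\|=\sum_j|\lambda_j|=\max_{\alpha\in\mathcal B}\langle\alpha,\omega\rangle\,.
$$
It is a norm, and $\mathcal B$ is the unit ball of the dual norm.

We recall some standard facts; see \cite[Appendix D]{lawson-michelsohn}. A spin$^c$ structure determines a bundle of spinors, with a Hermitian product $(\cdot,\cdot)$ that we take to be linear in the first variable. A spin$^c$ connection $\nabla$ has curvature
\begin{equation}
\mathbf R(e_a,e_b)=-\frac14\sum_{c,d}R_{abcd}\,e_ce_d+i\omega_{ab}\,,
\label{eq:curvature}
\end{equation}
where vectors act by Clifford multiplication and $\omega$ is a closed real $2$-form. If $\zeta$ is a real $1$-form, then $\nabla+i\zeta$ is again a spin$^c$ connection, and its $2$-form is $\omega+d\zeta$. So $\omega$ can be any smooth form in a fixed de Rham class $\mathcal C$. The Dirac operator satisfies the Lichnerowicz formula
\begin{equation}
D^2=\nabla^*\nabla+\frac14\Sc+\frac i2\sum_{a,b}\omega_{ab}\,e_ae_b\,.
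\label{eq:lichnerowicz}
\end{equation}
Its index is $\int_Me^{c_1/2}\widehat A(M)$, where $c_1$ is the Chern class of the determinant line bundle. If the index is not zero, then for \emph{every} $\omega\in\mathcal C$ there is a spinor $\psi\not\equiv0$ with $D\psi=0$.

Suppose that $M$ is spin$^c$ and that $x^n\ne0$ for some $x\in H^2(M;\R)$. By approximation and scaling we may take $x$ integral. Twisting by the line bundle with Chern class $jx$ gives the index $\int_Me^{jx+c_1/2}\widehat A(M)$, a polynomial in $j$ with leading coefficient $\int_Mx^n/n!\ne0$. Hence $M$ is admissible. This covers symplectic manifolds, which are almost complex, and homotopy complex projective spaces, which are spin$^c$ because $H^3(M;\mathbb Z)=0$.

With a smooth spinor field $\psi$ we associate
$$
\rho=|\psi|^2\,,\qquad\theta(X)=\im(\nabla_X\psi,\psi)\,,\qquad\eta(X,Y)=\im(XY\psi,\psi)\,.
$$
Then $\eta$ is a $2$-form, and $\eta\in\rho\,\mathcal B$ at each point. If $D\psi=0$, integration of \eqref{eq:lichnerowicz} gives
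\begin{equation}
\int\bigl(|\nabla\psi|^2+\tfrac14\Sc\,\rho\bigr)=\int\langle\omega,\eta\rangle\le\int\|\omega\|\rho\,.
\label{eq:upper}
\end{equation}
We have no bound for the right side. However, the curvature $\omega$ also forces $\nabla\psi$ to be large, in the following sense.

\begin{lem}\label{lem:lower}
Let $\psi$ be a smooth spinor field. At any point, for every real covector $\xi$ and every $\alpha\in\mathcal B$,
$$
|\nabla\psi|^2\ge\langle\xi,d\rho\rangle-\rho|\xi|^2+\bigl(\langle\alpha,\omega\rangle-\tfrac14\beta\bigr)\rho-\langle\alpha,d\theta-2\,\xi\wedge\theta\rangle\,.
$$
\end{lem}

\begin{proof}
Put $\chi_a=\nabla_a\psi-\xi_a\psi$, and define a $2$-form $\tau$ by
$$
\tau_{ab}=2\im(\chi_a,\chi_b)=2\im(\nabla_a\psi,\nabla_b\psi)+2(\xi\wedge\theta)_{ab}\,.
$$
Differentiating $\theta$ and using \eqref{eq:curvature}, we find
$$
(d\theta)_{ab}=\rho\,\omega_{ab}-\frac14\sum_{c,d}R_{abcd}\,\eta_{cd}-2\im(\nabla_a\psi,\nabla_b\psi)\,.
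$$
Add these two identities and pair with $\alpha$. By \eqref{eq:beta},
$$
\begin{aligned}
\langle\alpha,\tau\rangle+\langle\alpha,d\theta-2\,\xi\wedge\theta\rangle&=\rho\langle\alpha,\omega\rangle-\frac18\sum R_{abcd}\,\alpha_{ab}\,\eta_{cd}\\
&\ge\bigl(\langle\alpha,\omega\rangle-\tfrac14\beta\bigr)\rho\,.
\end{aligned}
$$
On the other hand, in a frame that puts $\tau$ in normal form,
$$
\langle\alpha,\tau\rangle\le\|\tau\|\le\sum_j2|\chi_{2j-1}||\chi_{2j}|\le\sum_a|\chi_a|^2\,,
$$
and the last sum equals $|\nabla\psi|^2-\langle\xi,d\rho\rangle+\rho|\xi|^2$.
\end{proof}

\section{Weighted calibrations: Proof of Theorem 3}

Suppose that we could find a smooth $\omega\in\mathcal C$ and a coclosed form $\alpha$, with values in $\mathcal B$, such that $\langle\alpha,\omega\rangle=\|\omega\|$. Then Lemma \ref{lem:lower} with $\xi=0$ would cancel the right side of \eqref{eq:upper}. Such an $\omega$ would have least total mass in its class, and $\alpha$ would be the calibration dual to it, as in Federer \cite{federer}. But mass minimizers are in general singular. We shall instead choose forms that nearly maximize the lowest eigenvalue of an operator $-\Delta+V-\eps\|\omega\|$. They nearly minimize a weighted mass, and the equation satisfied by the weight supplies a positive term that absorbs the errors. The use of a first eigenfunction as a weight is familiar from the slicing method of Schoen and Yau \cite{schoen-yau}.

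Let $H^1$ be the Sobolev space of real functions on $M$, and let
$$
\mathcal U=\Bigl\{u\in H^1:\ u\ge0,\ \int u^2=1\Bigr\}\,.
$$
For $u_0,u_1\in\mathcal U$ and $0\le t\le1$, the function $u_t=\bigl((1-t)u_0^2+tu_1^2\bigr)^{1/2}$ is in $\mathcal U$, and
\begin{equation}
|du_t|^2\le(1-t)|du_0|^2+t|du_1|^2\,.
\label{eq:hidden}
\end{equation}
We shall use the following form of Fan's minimax theorem \cite{fan} twice.

\begin{lem}\label{lem:minimax}
Let $G:\mathcal U\times\mathcal C\to\R$ be concave in $\omega$. Suppose that for each $\omega$ the sublevel sets of $G(\cdot,\omega)$ are weakly compact in $H^1$, and that always $G(u_t,\omega)\le(1-t)G(u_0,\omega)+tG(u_1,\omega)$. If $\min_uG(u,\omega)\le c$ for every $\omega\in\mathcal C$, then a single $u\in\mathcal U$ satisfies $G(u,\omega)\le c$ for every $\omega\in\mathcal C$.
\end{lem}

\begin{proof}
By compactness it is enough, given $c'>c$ and $\omega_1,\dots,\omega_r$, to find $u$ with $G(u,\omega_j)\le c'$ for all $j$. Consider the set of $z\in\R^r$ for which some $u$ satisfies $G(u,\omega_j)\le z_j$ for all $j$. It is convex, and it is preserved by increasing any coordinate. If it omitted $(c',\dots,c')$, a separating hyperplane would give $t_j\ge0$ with $\sum t_j=1$ and $\sum t_jG(u,\omega_j)\ge c'$ for all $u$. By concavity, $G(u,\sum t_j\omega_j)\ge c'$ for all $u$, contrary to hypothesis.
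\end{proof}

Put $V=\frac14(\Sc-\beta)$ and $Q(u)=\int(|du|^2+Vu^2)$. Theorem 3 asserts that $\lambda=\min_{\mathcal U}Q$ is at most zero. Fix $\omega_0\in\mathcal C$ and $\eps>0$, and define
$$
\Lambda=\sup_{\omega\in\mathcal C}\ \min_{u\in\mathcal U}\Bigl(Q(u)-\eps\int\|\omega\|u^2\Bigr)\,.
$$
Clearly
\begin{equation}
\lambda-\eps\max_M\|\omega_0\|\le\Lambda\le\lambda\,.
\label{eq:Lambda}
\end{equation}

\begin{lem}\label{lem:weight}
There exist a function $w\in H^1$ with a positive lower bound, a measurable $2$-form $\alpha$ with values in $\mathcal B$, a sequence $\omega_j\in\mathcal C$, and a continuous nonnegative quadratic form $P$ on $H^1$, with the following properties.
\par$(i)$ For every $u\in H^1$,
$$
\lim_{j\to\infty}\int\|\omega_j\|u^2=\lim_{j\to\infty}\int\langle\alpha,\omega_j\rangle u^2=P(u)\,.
$$
\par$(ii)$ If $u\in\mathcal U$ and $\rho=u^2$ is smooth, then $\xi=dw/w$ satisfies
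$$
\int\bigl(\langle\xi,d\rho\rangle-\rho|\xi|^2+V\rho\bigr)=\Lambda+\eps P(u)\,.
$$
\par$(iii)$ For every smooth $1$-form $\theta$,
$$
\int\langle\alpha,d\theta-2\,\xi\wedge\theta\rangle=0\,.
$$
\end{lem}

\begin{proof}
By \eqref{eq:hidden} and Rellich's theorem, Lemma \ref{lem:minimax} applies to $Q(u)-\eps\int\|\omega\|u^2$, with $c=\Lambda$. It gives $w\in\mathcal U$ such that
\begin{equation}
Q(w)-\Lambda\le\eps\mu\,,\qquad\text{where}\quad\mu=\inf_{\omega\in\mathcal C}\int\|\omega\|w^2\,.
\label{eq:w}
\end{equation}
By the definition of $\Lambda$, for each $j\ge1$ there is $\omega_j\in\mathcal C$ for which the quadratic form
$$
Q_j(u)=Q(u)-\eps\int\|\omega_j\|u^2-\Bigl(\Lambda-\frac1j\Bigr)\int u^2
$$
is nonnegative on $\mathcal U$, and hence on $H^1$, as $Q_j(u)=Q_j(|u|)$. In particular
\begin{equation}
\int\|\omega_j\|u^2\le C\int(|du|^2+u^2)\,,\qquad u\in H^1,
\label{eq:uniform}
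\end{equation}
where $C$ depends on $\eps$ but not on $j$. From \eqref{eq:w},
$$
0\le Q_j(w)\le\frac1j-\eps\Bigl(\int\|\omega_j\|w^2-\mu\Bigr)\,.
$$
The quantity in parentheses is nonnegative, and therefore
\begin{equation}
Q_j(w)\to0\,,\qquad\int\|\omega_j\|w^2\to\mu\,.
\label{eq:limits}
\end{equation}

For fixed $v\in H^1$ the numbers $Q_j(v)$ are bounded, so the Cauchy--Schwarz inequality for $Q_j$ shows that $Q_j(w,v)\to0$. That is,
\begin{equation}
\int\bigl(\langle dw,dv\rangle+(V-\Lambda)wv\bigr)=\eps\lim_{j\to\infty}\int\|\omega_j\|wv\,,
\label{eq:euler}
\end{equation}
the existence of the limit being part of the conclusion. Taking $v\ge0$, we see that $w$ is a nonnegative weak supersolution of $-\Delta+V-\Lambda$. Since $w\not\equiv0$ and $M$ is compact and connected, the weak Harnack inequality \cite[Theorem 8.18]{gilbarg-trudinger} gives $\operatorname{ess\,inf}w>0$.

We may therefore take $v=\rho/w$ in \eqref{eq:euler}, for any smooth function $\rho$. It follows that $P(u)=\lim\int\|\omega_j\|u^2$ exists for smooth $u$. By \eqref{eq:uniform} and density, the limit exists for all $u\in H^1$ and is a continuous quadratic form. The same choice of $v$ gives $(ii)$, since $\langle dw,d(\rho/w)\rangle=\langle\xi,d\rho\rangle-\rho|\xi|^2$.

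Next consider the Banach space of measurable $2$-forms with norm $\int\|\omega\|w^2$. The distance from $\omega_0$ to the subspace of smooth exact forms is $\mu$. By the Hahn--Banach theorem and the duality of $L^1$ and $L^\infty$, there is a measurable $\alpha$ with values in $\mathcal B$ such that
\begin{equation}
\int\langle\alpha,d\theta\rangle w^2=0\,,\qquad\int\langle\alpha,\omega\rangle w^2=\mu
\label{eq:calibration}
\end{equation}
for all smooth $1$-forms $\theta$ and all $\omega\in\mathcal C$. The functions $\delta_j=\|\omega_j\|-\langle\alpha,\omega_j\rangle$ satisfy $0\le\delta_j\le2\|\omega_j\|$, and $\int\delta_jw^2\to0$ by \eqref{eq:limits}. As $w$ is bounded below, $\int\delta_ju^2\to0$ for smooth $u$. By \eqref{eq:uniform} and density, the same is true for all $u\in H^1$. This proves $(i)$.

Formally, $(iii)$ is the first identity of \eqref{eq:calibration} applied to $\theta/w^2$. That form need not be smooth, so we argue in a coordinate chart, with volume element $\sqrt g\,dx$. For each fixed index $b$, the identity says that the vector field $Z$ with components $Z^a=w^2\sqrt g\,\alpha^{ab}$ has zero Euclidean divergence as a distribution. The function $q=w^2$ is in $W^{1,1}$ and is bounded below, and locally $|Z|\le C'q$. Let $Z_s$ and $q_s$ be the convolutions with a standard nonnegative mollifier. Then $|Z_s|\le C'q_s$ and
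$$
\operatorname{div}(Z_s/q_s)=-(Z_s/q_s^2)\cdot\nabla q_s\,.
$$
As $s\to0$, the fields $Z_s/q_s$ and $Z_s/q_s^2$ stay bounded and converge almost everywhere, while $\nabla q_s\to\nabla q$ locally in $L^1$. We may thus pass to the limit, and obtain
$$
\sum_a\partial_a\bigl(\sqrt g\,\alpha^{ab}\bigr)=-2\sum_a\sqrt g\,\alpha^{ab}\xi_a
$$
in the sense of distributions. This is $(iii)$ for $\theta$ supported in the chart, and a partition of unity gives the general case.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Choose a spin$^c$ structure with nonzero index, and let $w$, $\alpha$, $\omega_j$ and $P$ be as in Lemma \ref{lem:weight}. Given any $\omega\in\mathcal C$, take a connection with this $2$-form and a spinor $\psi$ with $D\psi=0$ and $\int|\psi|^2=1$. Then $u=|\psi|$ belongs to $\mathcal U$, and $\rho=u^2$ is smooth. Integrate the inequality of Lemma \ref{lem:lower}, with $\xi=dw/w\in L^2$. By $(ii)$ and $(iii)$,
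$$
\int\bigl(|\nabla\psi|^2+\tfrac14\Sc\,\rho\bigr)\ge\Lambda+\eps P(u)+\int\langle\alpha,\omega\rangle u^2\,.
$$
Comparison with \eqref{eq:upper} gives
\begin{equation}
\eps P(u)-\int\bigl(\|\omega\|-\langle\alpha,\omega\rangle\bigr)u^2\le-\Lambda\,.
\label{eq:first}
\end{equation}
From \eqref{eq:upper} and Kato's inequality $|du|\le|\nabla\psi|$ we also have
\begin{equation}
\int|du|^2-\int\|\omega\|u^2\le c_0\,,\qquad c_0=\tfrac14\max_M|\Sc|\,.
\label{eq:second}
\end{equation}

Define, on all of $\mathcal U\times\mathcal C$,
$$
G(u,\omega)=\eps\int|du|^2+\eps P(u)-\int\bigl((1+\eps)\|\omega\|-\langle\alpha,\omega\rangle\bigr)u^2\,.
$$
Adding $\eps$ times \eqref{eq:second} to \eqref{eq:first}, we see that for each $\omega$ some $u$ satisfies $G(u,\omega)\le\eps c_0-\Lambda$.

We check the hypotheses of Lemma \ref{lem:minimax}. The function $G$ is concave in $\omega$ because the mass is a norm. By $(i)$ we have $P(u_t)=(1-t)P(u_0)+tP(u_1)$, so the condition on $u_t$ follows from \eqref{eq:hidden}. For fixed $\omega$ the coefficient of $u^2$ in the last integral is bounded, and $P\ge0$, so the sublevel sets are bounded in $H^1$. They are weakly closed by Rellich's theorem, since $P$ is continuous and convex and hence weakly lower semicontinuous.

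Consequently there is one function $u\in\mathcal U$ such that
$$
G(u,\omega_j)\le\eps c_0-\Lambda\qquad\text{for all }j\,.
$$
By $(i)$, the left side tends to $\eps\int|du|^2\ge0$. Hence $\Lambda\le\eps c_0$, and \eqref{eq:Lambda} gives
$$
\lambda\le\eps\Bigl(c_0+\max_M\|\omega_0\|\Bigr)\,.
$$
Neither $c_0$ nor $\omega_0$ depends on $\eps$, so $\lambda\le0$.
\end{proof}

\section{The Veronese embedding and other examples}

We begin with the extremal mapping, and then examine the hypotheses of the theorems.

\medskip
\noindent{\bf Example 1:} The metric induced by \eqref{eq:veronese} is a multiple of the Fubini--Study metric. Its geodesics are the curves $[z(t)]$ with $z(t)=z_0\cos t+z_1\sin t$, where $z_0,z_1\in\mathbb C^{n+1}$ are orthonormal. Along such a curve
$$
2zz^*=(z_0z_0^*+z_1z_1^*)+(z_0z_0^*-z_1z_1^*)\cos2t+(z_0z_1^*+z_1z_0^*)\sin2t\,.
$$
The last two matrices are orthogonal and have norm $\sqrt2$. So $\Phi$ maps each geodesic to a circle of radius $\sqrt{(n+1)/(2n)}$, whence $\kappa(\Phi)^2=2n/(n+1)$ and $S_1\Phi\equiv n/(n+1)$. If $T$ is a M\"obius transformation of the sphere, then $T\circ\Phi$ has the same Schwarzian. Thus the normalization $\sigma\ge0$ in Theorem 2 is needed even when equality holds in \eqref{eq:criterion}.

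\medskip
\noindent{\bf Example 2:} Chodosh and Li \cite{chodosh-li} construct an immersion of $S^2\times S^{2n-2}$ into a unit ball with $\kappa^2=5/3$. For $n\ge6$ this is less than $2n/(n+1)$. The manifold is simply connected and spin, and every metric on it has a nonzero harmonic $2$-form. So these properties cannot replace admissibility in Theorem 1.

\medskip

Theorem 3 has a consequence that involves no ball. The inequality $\beta\le|h|^2$ of Lemma \ref{lem:gauss} used only the Gauss equation, so $\Sc-\beta\ge|H|^2-2|h|^2$ for every immersion into Euclidean space.

\begin{cor}
No admissible manifold, and in particular no closed symplectic manifold, has an immersion into Euclidean space with $|h|^2<\frac12|H|^2$ at every point.
\end{cor}

The constant is best possible in each dimension, since the product of $n$ unit $2$-spheres has $|h|^2=2n$ and $|H|^2=4n$.

Finally, the M\"obius invariance of $S_1$ carries Theorem 1 over to the other space forms. Normal curvature in curved domains has been studied by Raffaelli \cite{raffaelli}.

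\begin{cor}
Let $F$ be an immersion of an admissible manifold $M^{2n}$ into a closed ball of radius $r$ in the simply connected space form of curvature $K=\pm1$, with $r\le\pi/2$ if $K=1$. Put $s=\sin r$ if $K=1$ and $s=\sinh r$ if $K=-1$. Then the normal curvature of $F$ in the space form satisfies
$$
\bigl(\kappa(F)^2+K\bigr)s^2\ge\frac{2n}{n+1}\,,
$$
with equality for a Veronese embedding of $\CP^n$ in the boundary sphere.
\end{cor}

\begin{proof}
Use the model $4|dx|^2/(1+K|x|^2)^2$. A unit-speed curve of geodesic curvature $\kappa$, regarded as a curve in $\R^N$, has $S_1=\frac12(\kappa^2+K)$. For $K=1$ this follows from Theorem A after composing with \eqref{eq:stereo}. For $K=-1$, pass to the half-space model, with vertical unit vector $e$. There the Euclidean speed $v$ equals the height. If $\mathbf t$ and $\mathbf k$ are the Euclidean unit tangent and curvature vector, then
$$
v'/v=\langle\mathbf t,e\rangle\,,\qquad(v'/v)'=v\langle\mathbf k,e\rangle\,,\qquad\kappa=\bigl|v\mathbf k+e-\langle\mathbf t,e\rangle\mathbf t\bigr|\,,
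$$
and the claim follows from \eqref{eq:S1}.

We may take the ball to be $|x|\le a$, where $a\le1$ and $s=2a/(1+Ka^2)$. The map $x\mapsto\Pi(x/a)$ multiplies lengths by $a(1+K|x|^2)/(a^2+|x|^2)$, which is at least $1/s$ on the ball. Let $\mathbf g$ be $s^{-2}$ times the metric induced by $F$. Then $f=\Pi(F/a)$ has $\sigma\ge0$ and $2S_1f\le(\kappa(F)^2+K)s^2$, so Theorem 2 gives the inequality. For a Veronese embedding in the boundary sphere, $f$ is the isometric embedding of Example 1, and equality holds.
\end{proof}

\end{document}
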